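# A sharp sphere theorem for pseudohermitian 3-manifolds and the rigidity of spherical CR structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ and $A_{11}$ be the Tanaka–Webster curvature and torsion of a closed pseudohermitian 3-manifold. We prove that if $R\ge 2|A_{11}|$, with strict inequality somewhere, then the manifold is diffeomorphic to a spherical space form. If the CR structure is spherical, then it is a quotient of the standard CR sphere and every spherical deformation of it is trivial. The constant 2 is optimal in both statements, and we determine the topology in the borderline case. This removes all derivative hypotheses from a rigidity theorem of J.-H. Cheng. The same method proves the CR Lichnerowicz–Obata theorem in dimension three with no assumption on the CR Paneitz operator.

## 1. Introduction

Throughout, $(M,J,\theta)$ is a smooth, closed, connected, strictly pseudoconvex pseudohermitian 3-manifold. We use the conventions of [Ch]. Tensors are written in a unitary frame $\{Z_1,Z_{\bar1},T\}$, with $d\theta=i\theta^1\wedge\theta^{\bar1}$. We write $R$ for the Tanaka–Webster curvature, $A=A_{11}$ for the torsion, and $|A|=|A_{11}|$. The sub-Laplacian is $\Delta u=u_{1\bar1}+u_{\bar11}$, and $\lambda_1$ is the first positive eigenvalue of $-\Delta$. The standard sphere $S^3\subset\mathbb C^2$ has $R=2$, $A=0$ and $\lambda_1=1$.

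A CR structure is *spherical* if it is locally equivalent to $S^3$. A spherical structure $J$ is *rigid* if every smooth family $J_t$ of spherical structures with $J_0=J$ satisfies $\dot J_0=\mathcal L_YJ$ for some vector field $Y$.

### Previous results

**Rigidity.** Cheng [Ch, Theorem B] proved that a spherical $J$ is rigid if some contact form satisfies three conditions: $R>0$, the inequality
$$\tfrac38R^2-2R|A_{11,1}|^{2/3}-25|A|^2>0, \tag{1}$$
and a further inequality involving second derivatives of $R$ and $A$. These conditions force $R>\sqrt{200/3}\,|A|$, and $\sqrt{200/3}\approx 8.16$.

Chang, Kuo and Lin [CKL] showed that certain pinched spherical structures are Sasakian space forms. Their hypotheses include constant $R$, a nonnegative CR Paneitz operator and pluriharmonic $Q$-curvature.

**Topology.** The Myers theorems of Rumin [Ru] and of Agrachev, Barilari and Rizzi [ABR] give finiteness of $\pi_1(M)$. When $A\neq0$, their hypotheses involve derivatives of $A$. Cao, Chang and Chen [CCC] studied the conditions $R>c|A|$, and state that $R>|A|$ yields a Riemannian metric of positive scalar curvature. This does not make $\pi_1(M)$ finite.

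Case and Yang [CY] proved a sphere theorem under hypotheses of a different kind. A universally embeddable $M$ with nonnegative CR Yamabe constant and positive total $Q'$-curvature is contact diffeomorphic to a quotient of $S^3$.

**Eigenvalues.** In dimension at least five, the sharp CR Lichnerowicz estimate is due to Greenleaf [Gr] and Li–Luk [LL], and its equality case to Li–Wang [LW]. In dimension three the curvature hypothesis reads $R-2|A|\ge k>0$. Chiu [Chi] proved $\lambda_1\ge k/2$, assuming in addition that the CR Paneitz operator is nonnegative. Under the same extra assumption, equality characterizes the sphere [LW, IV].

The extra assumption holds for embeddable structures, by Takeuchi [Ta]. It fails for Rossi spheres arbitrarily close to the standard one [CCY], although these satisfy $R>2|A|$. The unconditional three-dimensional case was left open in [LW].

### New results

**Theorem 1 (sphere theorem).** *Suppose $R\ge2|A|$ on $M$. Then one of the following holds.*

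* (a) *$\pi_1(M)$ is finite, and $M$ is diffeomorphic to a spherical space form.*
* (b) *$R\equiv0$ and $A\equiv0$, so $M$ is locally the flat Heisenberg group.*
* (c) *$R\equiv2|A|\not\equiv0$, and $M$ is finitely covered by $S^1\times S^2$.*

*In particular, (a) holds if $R>2|A|$ at one point.*

Theorem 1 does not assume that $J$ is spherical or embeddable.

**Theorem 2 (sharp rigidity).** *Let $J$ be spherical. The following are equivalent.*

* (i) *Some contact form satisfies $R\ge2|A|$, with strict inequality at one point.*
* (ii) *$(M,J)$ is CR equivalent to $S^3/\Gamma$, where $\Gamma\subset U(2)$ is finite and acts freely.*

*In this case, let $J_t$ be any smooth family of spherical structures, parametrized by an interval, with $J_0=J$. Then $J_t=\Psi_t^*J$ for a smooth isotopy $\Psi_t$. In particular, $J$ is rigid.*

**Theorem 3 (optimality).** *There is a spherical CR structure on $S^1\times S^2$ which is not rigid and which has a contact form with $R\equiv2|A|\not\equiv0$. For every $c<2$, it also has a contact form with $R>c|A|$ everywhere.*

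Thus Theorem 2 contains Cheng's Theorem B, and the constant 2 cannot be lowered in Theorem 1 or Theorem 2.

**Theorem 4 (Lichnerowicz–Obata).** *If $R-2|A|\ge k$ for a constant $k>0$, then $\lambda_1\ge k/2$. Equality holds if and only if $(M,J,\theta)$ is the standard sphere, with $\theta$ scaled so that $R=k$.*

The proofs use the non-self-adjoint operator
$$L=\Delta+\sqrt3\,T .$$
Up to sign, this is the operator $L_{i\sqrt3}$ used by Cheng and Lee [CL] and by Cheng [Ch] to study CR automorphisms. For functions, identity (6) below is an integrated form of [Ch, (2.7)]. The new step is to use $L$ in place of $\Delta$ to choose representatives of cohomology classes. For Theorem 4, we apply the identity to $L^{-1}\varphi$ rather than to the eigenfunction $\varphi$. No Paneitz term then appears.

To pass from Betti numbers to fundamental groups we use the theorems of Perelman and Agol. These are not needed for Proposition 7 or for Theorem 4.

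## 2. The operator $L$

Integrals are taken over $M$ with respect to $dv=\theta\wedge d\theta$, and $\|\cdot\|$ is the $L^2$ norm. For a function $u$ and a $(1,0)$-form $\sigma_1\theta^1$, we have the standard identities ([Le2], [Ch, Lemma 2.1])
$$u_{1\bar1}-u_{\bar11}=iu_0,\qquad u_{01}-u_{10}=Au_{\bar1},\qquad \sigma_{1,1\bar1}-\sigma_{1,\bar11}=i\sigma_{1,0}+R\sigma_1, \tag{2}$$
and the divergence formula $\int\sigma_{1,\bar1}=0$.

A closed real 1-form is locally $du$, with $u$ determined up to a constant. We call $u$ a *potential*. All derivatives of a potential, including $Lu$, are globally defined and satisfy (2). Every smooth real function is a potential.

Put $\kappa=1-i\sqrt3=2e^{-i\pi/3}$. For a potential $u$,
$$u_{1\bar1}=\tfrac12(\Delta u+iu_0),\qquad Lu=2\operatorname{Re}(\kappa u_{1\bar1}). \tag{3}$$
Hence, for every smooth real function $v$,
$$\int v\,Lu=-2\operatorname{Re}\int\kappa\,u_1v_{\bar1}. \tag{4}$$
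In particular $\int Lu=0$. Applying the third identity of (2) to $u_1$, and then using the second, gives
$$u_{11\bar1}=\tfrac12(\Delta u+3iu_0)_1+Ru_1-iAu_{\bar1}. \tag{5}$$

**Lemma 5.** *If $h$ is a smooth real function with $\int h=0$, then $Lv=h$ has a smooth real solution $v$ on $M$.*

*Proof.* Let $W$ be the completion of the smooth real functions of mean zero in the norm $\|v_1\|$. Since $\lambda_1>0$, the space $W$ embeds in $L^2$. The bilinear form $B(v,w)=2\operatorname{Re}\int\kappa v_1w_{\bar1}$ is bounded on $W$. It satisfies $B(v,v)=2\|v_1\|^2$, because $\operatorname{Re}\kappa=1$.

By the Lax–Milgram lemma, there is $v\in W$ with $B(v,w)=-\int hw$ for all $w\in W$. This equation also holds for constant $w$, so $Lv=h$ in the sense of distributions. Locally, $L$ is a sum of squares of two vector fields spanning the contact plane, plus a real vector field. By Hörmander's theorem [Hö], $v$ is smooth. ∎

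**Lemma 6.** *Every potential $u$ satisfies*
$$\frac14\int(Lu)^2=\int\Big(|u_{11}|^2+R|u_1|^2-\operatorname{Re}\big(i\kappa Au_{\bar1}^2\big)\Big)\ \ge\ \int\Big(|u_{11}|^2+(R-2|A|)|u_1|^2\Big). \tag{6}$$

*Proof.* Multiply (5) by $u_{\bar1}$ and integrate by parts. Only derivatives of $u$ occur, so this is valid for potentials. Since $u_{\bar11}=\frac12(\Delta u-iu_0)$, we obtain
$$\begin{aligned}\int\Big(|u_{11}|^2+R|u_1|^2-iAu_{\bar1}^2\Big)&=\frac14\int(\Delta u+3iu_0)(\Delta u-iu_0)\\&=\frac14\int\Big((\Delta u)^2+3u_0^2+2iu_0\Delta u\Big).\end{aligned}$$
Multiply by $\kappa$ and take real parts. The last integrand becomes
$$(\Delta u)^2+3u_0^2+2\sqrt3\,u_0\Delta u=(Lu)^2 .$$
This proves the equality in (6). The inequality follows from $|\kappa|=2$. ∎

We will twice use the following **continuation principle**. Suppose the horizontal covariant derivatives of a finite collection of tensors are linear expressions in those tensors, with continuous coefficients. If all the tensors vanish at one point, then they vanish identically. Indeed, they satisfy a linear ODE along each horizontal curve, and by Chow's theorem any two points of $M$ are joined by such a curve.

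## 3. Proof of Theorem 1

**Proposition 7.** *Suppose $R\ge2|A|$ and $H^1(M;\mathbb R)\ne0$. Then $R\equiv2|A|$. Moreover, either $R\equiv0$, or $M$ is diffeomorphic to $S^1\times S^2$.*

*Proof.* **Step 1: a special representative.** Let $\tilde u$ be a potential of a closed, non-exact 1-form. Since $\int L\tilde u=0$, Lemma 5 gives a function $v$ with $Lv=-L\tilde u$. The potential $u=\tilde u+v$ satisfies $Lu=0$ and $du\not\equiv0$. Also $u_1\not\equiv0$, since otherwise $u_0\equiv 0$ by (2).

By (6), $u_{11}=0$, and equality holds at every point in
$$\operatorname{Re}(i\kappa Au_{\bar1}^2)\le2|A||u_1|^2\le R|u_1|^2 .$$
Therefore
$$i\kappa Au_{\bar1}^2=2|A||u_1|^2=R|u_1|^2. \tag{7}$$
If $R>2|A|$ everywhere, this is already a contradiction. The remaining steps treat the borderline case.

**Step 2: a closed system.** Put
$$g=u_0,\qquad \omega=\tfrac12(-\sqrt3+i)=e^{5\pi i/6},\qquad b=\bar\omega u_1 .$$
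We regard $b$ as the coefficient of a $(1,0)$-form. Since $\Delta u=-\sqrt3g$, formula (3) gives $u_{1\bar1}=\omega g$. Thus $b_{,1}=0$ and $b_{,\bar1}=g$.

Since $\kappa\bar\omega^2=2$, equation (7) becomes $2iA\bar b^2=R|b|^2$. Hence $2iA\bar b=Rb$ everywhere. Now (5) reads
$$0=\tfrac12(-\sqrt3+3i)g_1+\big(\omega-\tfrac12\bar\omega\big)Rb=\tfrac12(-\sqrt3+3i)\big(g_1+\tfrac12Rb\big).$$
The third identity of (2), applied to $b$, gives $-g_1=ib_{,0}+Rb$. Altogether,
$$b_{,1}=0,\qquad b_{,\bar1}=g,\qquad g_1=-\tfrac12Rb,\qquad b_{,0}=\tfrac i2Rb=-A\bar b. \tag{8}$$

By the continuation principle, $b$ and $g$ have no common zero. By (8), at a zero of $b$ the derivative of $b$ along the contact plane is an isomorphism. So $b$ is transverse to the zero section, and $K=\{b=0\}$ is a finite, possibly empty, union of embedded circles. Its complement is dense, so (7) gives $R\equiv2|A|$.

From now on assume $R\not\equiv0$.

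**Step 3: a flow along which $|b|$ is concave.** Let $\beta=b\theta^1+\bar b\theta^{\bar1}$. The structure equations give
$$d\beta=(\overline{b_{,\bar1}}-b_{,\bar1})\,\theta^1\wedge\theta^{\bar1}+2\operatorname{Re}\big((b_{,0}+A\bar b)\,\theta\wedge\theta^1\big).$$
So (8) implies $d\beta=0$. It also implies $d|b|^2=g\beta$. On $M\setminus K$ define
$$F=|b|,\qquad \eta=\beta/F,\qquad X=\frac{\bar bZ_1+bZ_{\bar1}}{2F}.$$
Then
$$dF=\tfrac12g\,\eta,\qquad d\eta=0,\qquad \eta(X)=1,\qquad XF=\tfrac12g,\qquad XXF=-\tfrac14RF\le0. \tag{9}$$
In particular, the local flow $\Phi_s$ of $X$ preserves $\eta$. Moreover, $\operatorname{div}(FX)=\operatorname{Re}b_{,\bar1}=g=2XF$. Hence $\operatorname{div}(X/F)=0$, and the flow preserves the measure $dv/F$.

If $K$ were empty, $X$ would be complete. Along each trajectory, $F$ would be a positive concave function on $\mathbb R$, hence constant. Then (9) would give $R\equiv0$. So $K\neq\emptyset$.

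**Step 4: topology.** By transversality, for small $\varepsilon>0$ the set $\{F\le\varepsilon\}$ is a disjoint union of solid tori, one around each component of $K$. We may assume that $g$ does not vanish on these solid tori. Let $N$ be one of them. Replacing $u$ by $-u$ if necessary, assume $g>0$ on $N$. By (9), the torus $\Sigma=\partial N$ is an integral surface of $\eta$, and $X$ points out of $N$ along $\Sigma$.

Let $[0,\ell)$ be the maximal interval on which $\Phi_s$ is defined on all of $\Sigma$. Each $\Phi_s(\Sigma)$ is a connected integral surface of $\eta$, so $F$ takes a constant value $f(s)$ on it. By (9), the function $f$ is positive and concave, with $f(0)=\varepsilon$ and $f'(0)>0$.

Suppose $\ell=\infty$. Then $f$ is nondecreasing, and $f(s)>\varepsilon$ for $s>0$. No trajectory returns to $\Sigma$, so $(s,x)\mapsto\Phi_s(x)$ is an injective local diffeomorphism on $(0,\infty)\times\Sigma$. By invariance, its image has infinite measure for $dv/F$. This is impossible, since $F\ge\varepsilon$ on the image and $M$ has finite volume.

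Hence $\ell<\infty$. By concavity, $f(s)$ has a limit as $s\to\ell$. The limit is zero, since otherwise the flow would stay in a compact subset of $M\setminus K$ and could be continued. So there is $s_1\in(0,\ell)$ with $f>\varepsilon$ on $(0,s_1)$, $f(s_1)=\varepsilon$ and $f'(s_1)<0$.

The torus $\Phi_{s_1}(\Sigma)$ lies in $\{F=\varepsilon\}$, and $g<0$ on it. It is therefore the boundary of another of the solid tori, say $N'$. The flow embeds $[0,s_1]\times\Sigma$ as a region joining $\partial N$ to $\partial N'$. The union of this region with $N$ and $N'$ is open and closed in $M$, so it equals $M$.

Thus $M$ is obtained by gluing two solid tori along their boundaries. Such a manifold is $S^3$, a lens space or $S^1\times S^2$. Only the last has $H^1(M;\mathbb R)\ne0$. ∎

We need two facts about a closed, connected, orientable 3-manifold $M$.

* **(T1)** If $\pi_1(M)$ is finite, then $M$ is diffeomorphic to a spherical space form.
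* **(T2)** If $\pi_1(M)$ is infinite, then some finite cover of $M$ has positive first Betti number.

Fact (T1) is due to Perelman [Pe]. Fact (T2) follows from geometrization. The hyperbolic case is Agol's theorem [Ag], the toroidal case is due to Kojima and Luecke, and the Seifert case is classical. For connected sums it follows from residual finiteness. See [AFW] for an account.

*Proof of Theorem 1.* The form $\theta\wedge d\theta$ orients $M$. If $\pi_1(M)$ is finite, then (T1) gives (a). Otherwise, lift $(J,\theta)$ to the finite cover given by (T2). The inequality $R\ge2|A|$ holds on the cover, and Proposition 7 gives (b) or (c). ∎

## 4. Proofs of Theorems 2 and 3

A spherical structure has a developing map $D:\widetilde M\to S^3$. This is a local CR diffeomorphism, equivariant under a holonomy homomorphism $\rho:\pi_1(M)\to PU(2,1)$. The pair $(D,\rho)$ is unique up to the action of $PU(2,1)$.

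The pair is obtained by integrating the flat Cartan connection [CM] along paths. That connection is built from finitely many derivatives of the CR structure. Hence, for a smooth family $J_t$ of spherical structures, we may choose $D_t$ and $\rho_t$ smoothly in $t$. If $\dot J_0=0$, we may choose them with $\dot\rho_0=0$. Here a CR structure is regarded as a complex line subbundle of $\mathbb CTM$, so the contact plane is allowed to vary.

*Proof of Theorem 2.* If (ii) holds, the standard contact form descends to $M$ and has $R=2$ and $A=0$. This gives (i).

Assume (i). By Theorem 1, the group $\Gamma=\pi_1(M)$ is finite, so $\widetilde M$ is compact. Then $D$ is a covering of $S^3$, hence a CR diffeomorphism. The finite group $\rho(\Gamma)$ fixes a point of the complex hyperbolic plane, so it is conjugate into $U(2)$. This gives (ii).

Now let $J_t$ be a smooth spherical family with $J_0=J$. As above, each $D_t$ is a diffeomorphism. The Lie algebra elements $e_t(\gamma)=\dot\rho_t(\gamma)\rho_t(\gamma)^{-1}$ satisfy
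$$e_t(\gamma\gamma')=e_t(\gamma)+\operatorname{Ad}_{\rho_t(\gamma)}e_t(\gamma').$$
Let $\xi_t$ be the average of $e_t$ over $\Gamma$. Averaging over $\gamma'$ gives $\xi_t=e_t(\gamma)+\operatorname{Ad}_{\rho_t(\gamma)}\xi_t$.

Let $G_t\in PU(2,1)$ solve $\dot G_tG_t^{-1}=\xi_t$ with $G_0=1$. The last identity says that $G_t^{-1}\rho_t(\gamma)G_t$ has zero $t$-derivative. It therefore equals $\rho_0(\gamma)$. So $D_0^{-1}\circ G_t^{-1}\circ D_t$ commutes with $\Gamma$, and descends to a CR diffeomorphism $\Psi_t:(M,J_t)\to(M,J)$. The family $\Psi_t$ is smooth, and $\Psi_0$ is the identity. ∎

*Proof of Theorem 3.* On the Heisenberg group $\mathbb H=\{(z,x)\in\mathbb C\times\mathbb R\}$, take
$$Z_1=\partial_z+i\bar z\,\partial_x,\qquad \theta_{\mathbb H}=\tfrac12(dx+iz\,d\bar z-i\bar z\,dz),\qquad w=|z|^2-ix .$$
Then $R=A=0$, the frame $Z_1$ is unitary and parallel, $w_1=2\bar z$ and $w_{\bar1}=0$.

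For $r>1$, let $M_r$ be the quotient of $\mathbb H\setminus\{0\}$ by the dilation $(z,x)\mapsto(rz,r^2x)$. These are the classical CR Hopf manifolds. They form a smooth family of spherical structures on $S^1\times S^2$.

*No $M_r$ is rigid.* The holonomy of a generator is the dilation. Its trace in the adjoint representation is
$$r^2+2r+2+2r^{-1}+r^{-2},$$
which has positive derivative for $r>1$. Suppose the derivative of the family at some $r$ were $\mathcal L_YJ$. Pulling back by the flow of $-Y$ would give a family with zero derivative at $r$ and with the same holonomies up to conjugacy. The trace would then have zero derivative, a contradiction.

*Curvature.* For $\theta=e^\sigma\theta_{\mathbb H}$, Lee's transformation laws [Le1] give
$$R=-2e^{-\sigma}\big(\Delta\sigma+|\sigma_1|^2\big),\qquad |A|=e^{-\sigma}|\sigma_{11}-\sigma_1^2|,$$
where the derivatives are taken with respect to $\theta_{\mathbb H}$. Let $\tau=\arg w\in[-\pi/2,\pi/2]$, which is smooth on $\mathbb H\setminus\{0\}$. Take $\sigma=-\log|w|+h(\tau)$ with $h$ smooth. Then $\theta$ descends to $M_r$.

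Put $m=\bar z/w$. We have
$$(\log|w|)_1=m,\quad \tau_1=-im,\quad Z_1m=-2m^2,\quad Z_{\bar1}m=\frac1w,\quad |m|^2=\frac{\cos\tau}{|w|}.$$
It follows that
$$\sigma_1=-m(1+ih'),\qquad \sigma_{11}-\sigma_1^2=m^2(1-h''+h'^2),\qquad \sigma_{1\bar1}=-\frac{1+ih'}{w}+|m|^2h''.$$
Therefore
$$e^hR=(2-4h''-2h'^2)\cos\tau+4h'\sin\tau,\qquad e^h|A|=|1-h''+h'^2|\cos\tau .$$

For $h=0$ we get $R=2\cos\tau=2|A|$. For the last assertion we may assume $0\le c<2$. Take $h=\varepsilon\tau^2/2$ with $0<\varepsilon<1$. Then
$$e^h(R-c|A|)=\big[2-c-(4-c)\varepsilon-(2+c)\varepsilon^2\tau^2\big]\cos\tau+4\varepsilon\tau\sin\tau .$$
For small $\varepsilon$ the bracket is positive on $[-\pi/2,\pi/2]$. The two terms are then nonnegative and have no common zero. So $R>c|A|$ everywhere. ∎

## 5. Proof of Theorem 4

**The estimate.** Write $\lambda=\lambda_1$, and let $\varphi\not\equiv0$ be real with $\Delta\varphi=-\lambda\varphi$. Then $\int\varphi=0$ and $\|\varphi_1\|^2=\frac\lambda2\|\varphi\|^2$. By Lemma 5, there is a smooth real function $u$ with $Lu=-\varphi$. Lemma 6 gives $k\|u_1\|^2\le\frac14\|\varphi\|^2$. By (4) and the Cauchy–Schwarz inequality,
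$$\|\varphi\|^2=2\operatorname{Re}\int\kappa u_1\varphi_{\bar1}\le4\|u_1\|\,\|\varphi_1\|\le\sqrt{2\lambda/k}\;\|\varphi\|^2. \tag{10}$$
Hence $\lambda\ge k/2$. Equality holds on the standard sphere scaled so that $R=k$.

**The equality case.** Assume $k=2\lambda$, and put $a=|A|$. As in [LW], we will show that $a$ is constant along the horizontal gradient flow of $\varphi$.

*Step 1: pointwise equations.* Equality in (10) gives $\kappa u_1=c\,\varphi_1$ for a constant $c>0$. It also gives equality in our use of (6), so
$$u_{11}=0,\qquad i\kappa Au_{\bar1}^2=2a|u_1|^2,\qquad (R-2a-k)u_1=0 .$$
Substitute $u_1=c\bar\kappa\varphi_1/4$ and use $\kappa^3=-8$. This yields
$$\varphi_{11}=0,\qquad A\varphi_{\bar1}=ia\varphi_1,\qquad R\varphi_1=(2\lambda+2a)\varphi_1. \tag{11}$$
Applying (3), (5) and (2) to $\varphi$ now gives
$$\varphi_{1\bar1}=\tfrac12(-\lambda\varphi+i\varphi_0),\qquad \varphi_{01}=i(\lambda+2a)\varphi_1,\qquad \varphi_{10}=i(\lambda+a)\varphi_1. \tag{12}$$

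The open set $U=\{\varphi_1\ne0\}$ is dense. Indeed, if $\varphi_1$ vanished on a nonempty open set, then $\varphi$ and $\varphi_0$ would vanish there by (12). The continuation principle, applied to $(\varphi,\varphi_1,\varphi_0)$, would give $\varphi\equiv0$.

*Step 2: $a$ is constant along the gradient flow.* The real function $\psi=(4u/c-\varphi)/\sqrt3$ satisfies $\psi_1=i\varphi_1$. Taking imaginary parts in $\psi_{1\bar1}=i\varphi_{1\bar1}$ gives $\psi_0=-\lambda\varphi$.

Let $E=4|\varphi_1|^2+\lambda\varphi^2$. By (11) and (12),
$$E_1=-2i\varphi_0\varphi_1=-2\varphi_0\psi_1,\qquad E_0=2\lambda\varphi\varphi_0=-2\varphi_0\psi_0 .$$
Thus $dE=-2\varphi_0\,d\psi$, and so $d\varphi_0\wedge d\psi=0$.

On $U$ we have $\psi_1\neq0$, and $a$ is smooth there by (11). So on $U$ the form $d\varphi_0$ is a multiple of $d\psi$, and (12) identifies the factor:
$$d\varphi_0=(\lambda+2a)\,d\psi .$$
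Differentiating gives $da\wedge d\psi=0$ on $U$.

The horizontal gradient $V=\varphi_{\bar1}Z_1+\varphi_1Z_{\bar1}$ satisfies $V\psi=0$ and $V\varphi=2|\varphi_1|^2$. Hence $Va=0$ on $U$.

*Step 3: the torsion vanishes.* Fix $p\in U$. Follow the trajectory of $V$ through $p$, forwards if $\varphi(p)\ge0$ and backwards otherwise. The trajectory stays in $U$, and $\varphi$ is strictly monotone along it. Let $q$ be a limit point of the trajectory at infinite time. Since $\varphi$ is constant on the limit set, which is invariant under the flow, we have $V\varphi(q)=0$. Thus
$$\varphi_1(q)=0,\qquad\varphi(q)\ne0,\qquad a(q)=a(p).$$
By (12), $\varphi_{\bar11}(q)\ne0$.

Take a curve through $q$, with parameter $s$ and initial velocity $\zeta Z_1+\bar\zeta Z_{\bar1}$. Since $\varphi_{\bar1\bar1}=0$, along this curve
$$\varphi_{\bar1}=s\,\zeta\,\varphi_{\bar11}(q)+O(s^2).$$
By (11), $\operatorname{Re}(A\varphi_{\bar1}^2)\equiv0$. The coefficient of $s^2$ gives
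$$\operatorname{Re}\big(A(q)\,\varphi_{\bar11}(q)^2\,\zeta^2\big)=0\qquad\text{for all }\zeta\in\mathbb C .$$
So $A(q)=0$, and hence $a(p)=0$. Since $U$ is dense, $A\equiv0$. By (11), $R\equiv k$.

*Step 4: identification of $M$.* Scale $\theta$ so that $k=2$ and $\lambda=1$. By Tanno's classification of Sasakian space forms [Tn], a complete, simply connected pseudohermitian 3-manifold with $A=0$ and $R=2$ is the standard sphere. So $M=S^3/\Gamma$, with $\Gamma\subset U(2)$ acting freely.

On $S^3$, the operator $-\Delta$ acts on spherical harmonics of bidegree $(j,l)$ by $2jl+j+l$. The lift of $\varphi$ has eigenvalue 1, so it is the restriction of a nonzero real linear function on $\mathbb C^2$. This function is $\Gamma$-invariant, so $\Gamma$ fixes its unique maximum point on $S^3$. Since the action is free, $\Gamma$ is trivial. ∎
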